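\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[margin=1in]{geometry}

\newcommand\bc{{\mathbb C}}
\newcommand\bq{{\mathbb Q}}
\newcommand\br{{\mathbb R}}
\newcommand\bz{{\mathbb Z}}
\newcommand\bp{{\mathbb P}}
\newcommand\sca{{\mathscr A}}
\newcommand\scb{{\mathscr B}}
\newcommand\scc{{\mathscr C}}
\newcommand\scd{{\mathscr D}}
\newcommand\sch{{\mathscr H}}
\newcommand\sck{{\mathscr K}}
\newcommand\scn{{\mathscr N}}
\newcommand\scp{{\mathscr P}}
\newcommand\scs{{\mathscr S}}
\newcommand\scv{{\mathscr V}}
\DeclareMathOperator\aut{Aut}
\DeclareMathOperator\out{Out}
\DeclareMathOperator\pmcg{PMod}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\supp{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{paso}{Step}
\theoremstyle{remark}
\newtheorem{obs}[thm]{Remark}
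\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntc}[thm]{Notation}
\newtheorem{cnt}[thm]{Construction}

\title{Coarse geometry and combinatorics of real line arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit two real arrangements of fourteen lines, conjugate over $\bq(\sqrt5)$, whose complements
have fundamental groups that are not quasi-isometric. More generally, every line arrangement can be
enlarged, over the same field, so that the combinatorics and the quasi-isometry type of the new group
determine the embedded topology of the original lines. This gives arbitrarily large families of
conjugate real arrangements with pairwise non-quasi-isometric groups. The main tool is a
quasi-isometric classification of the groups of supersolvable line arrangements with non-injective
monodromy.
\end{abstract}

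\maketitle

\section{Introduction}

G.~Rybnikov \cite{ry} showed that the combinatorics of a line arrangement $\sca$ in $\bp^2:=\bc\bp^2$
does not determine the group $G(\sca):=\pi_1(\bp^2\setminus\bigcup\sca)$. The first real arrangements
with equal combinatorics and different embeddings were found by Artal, Carmona, Cogolludo and Marco
\cite{accm}. Their arrangements $\sch^\pm$ have eleven lines and are conjugate over $\bq(\sqrt5)$. The
proof is a computer calculation with braid monodromies, and it does not distinguish the groups.
Non-isomorphic groups were later found for conjugate non-real arrangements \cite{acgm,gb} and for
non-conjugate real arrangements \cite{agv}; see \cite{suciu} for a recent account.

All these results concern invariants which may be lost in a finite cover. Here we show that Galois
conjugation of a real arrangement can change even the large-scale geometry of the group. Adding three
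lines to $\sch^\pm$, we obtain \emph{real arrangements $\scs^\pm$ of fourteen lines, conjugate over
$\bq(\sqrt5)$, such that $G(\scs^+)$ and $G(\scs^-)$ are not quasi-isometric} (Theorem~\ref{main}).
In particular, no finite cover of one complement is homotopy equivalent to a finite cover of the
other. The phenomenon is general: \emph{any conjugate arrangements with different ordered embeddings
are contained in conjugate arrangements, over the same fields, with non-quasi-isometric groups}
(Theorem~\ref{upgrade}). As an application, for every $m$ there is a real arrangement over
$\bq(\cos\frac{2\pi}m)$ whose conjugates have pairwise non-quasi-isometric groups
(Corollary~\ref{cyclo}). To our knowledge, no two arrangements with the same combinatorics had been
shown to have non-commensurable groups.

As in \cite{accm}, we project from a multiple point and study the monodromy. No machine computation is
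needed. The argument has three parts.

\begin{itemize}
\item
The groups involved are extensions of a free group by a free group, and we first recover the fibers
from the metric (\S\ref{fibers}). For extensions of closed surface groups this is known from work of
Farb, Mosher and Whyte \cite{fm,mo1}, and we borrow Whyte's use of supports of top-dimensional
cycles. For punctured fibers an additional argument is needed, since an arrangement may fiber in
several ways. We use the kernel of the monodromy, as Johnson \cite{jo} did for isomorphisms.

\item
Next we show that two such groups are quasi-isometric if and only if they are commensurable, and we
express this in terms of the monodromy groups (Theorem~\ref{class}). The model is Mosher's theorem on
fiber respecting quasi-isometries for closed fibers \cite{mo2}; see also \cite{fm,ddls}. Our proof
uses Dehn twists in place of pseudo-Anosov axes.

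\item
Finally, we compare monodromy groups up to commensurability. For $\scs^\pm$ this reduces to linear
algebra on a curve of genus two (\S\ref{example}). In the general case we add lines so that the
monodromy group records the whole braid monodromy (\S\ref{general}).
\end{itemize}

We do not decide whether the groups of $\sch^\pm$ themselves are quasi-isometric; these arrangements
are not supersolvable. Nor do we prove that every automorphism of $\overline\bq$ other than the
identity and complex conjugation changes some quasi-isometry type. Corollary~\ref{galois} reduces that
statement to its topological counterpart.

\section{Fibered arrangements}

We refer to \cite{primer} for standard facts on mapping class groups.

\begin{dfn}
Fix $O\in\bp^2$. A line is \emph{vertical} if it contains $O$, and \emph{horizontal} otherwise. An
arrangement $\sca$ is \emph{fibered} if its horizontal lines are not concurrent and every point where
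two of them meet lies on a vertical line of $\sca$. Such points will be called \emph{crossings}. A
vertical line of $\sca$ is \emph{idle} if it contains no crossing. It is \emph{simple} if it contains
exactly one crossing, and this crossing lies on exactly two horizontal lines.
\end{dfn}

Thus we consider all supersolvable arrangements except those whose horizontal lines are concurrent, in
which case the group is a product of two free groups.

\begin{ntc}
Let $\sca$ be fibered, with $n\geq3$ horizontal lines. Projection from $O$ makes its complement a
bundle over a sphere $B$ with at least three punctures. The fiber $\Sigma$ is a sphere with $n+1$
punctures, labeled by $O$ and by the horizontal lines. Writing $G:=G(\sca)$, we get an exact sequence
$$
1\to F\to G\xrightarrow{\ \pi\ }Q\to1,\qquad F:=\pi_1(\Sigma),\quad Q:=\pi_1(B),
$$
where $F$ and $Q$ are non-abelian free groups. Let $\rho:Q\to\pmcg(\Sigma)\subset\out(F)$ be the
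monodromy, with values in the pure mapping class group. Let $\Gamma:=\rho(Q)$, and let $E$ be the
preimage of $\Gamma$ in $\aut(F)$. Conjugation defines an epimorphism $G\to E$. Its kernel $Z$ is the
centralizer of $F$, and $\pi$ maps $Z$ isomorphically onto $\ker\rho$. Primes refer to a second
fibered arrangement $\sca'$.
\end{ntc}

\begin{obs}
\label{basic}
The monodromy around a vertical line is a multitwist. It is the product of the Dehn twists about
disjoint curves, one for each crossing on the line, enclosing the corresponding punctures. Hence
$\rho$ is not injective if there is an idle line. Also, $\pmcg(\Sigma)$ is a direct factor of a pure
braid group, so it is residually torsion-free nilpotent \cite{fr}. In particular it is torsion-free
and has unique roots.
\end{obs}

\begin{lema}
\label{four}
Let $I$ be a set of four punctures. The image of $\Gamma$ in the pure mapping class group of the
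sphere punctured at $I$ is trivial if the horizontal lines in $I$ are concurrent, and has finite index
otherwise. Moreover, $\Gamma$ contains a pseudo-Anosov class.
\end{lema}

\begin{proof}
The monodromy of $I$ is induced by the cross-ratio $B\to\bp^1\setminus\{0,1,\infty\}$. If the lines
are concurrent, projection from their common point shows that this map is constant. Otherwise some
point lies on exactly two of them, and there the cross-ratio tends to $0$, $1$ or $\infty$. It is then
a non-constant algebraic map, so its image in $\pi_1$ has finite index.

In particular $\Gamma$ is infinite. If it preserved an essential multicurve then, being pure, it would
fix a component $c$. As the horizontal lines are not concurrent, there are non-concurrent lines
$L,L',L''$ such that $c$ separates $O,L$ from $L',L''$. A subgroup of finite index would then fix an
essential curve in the four-punctured sphere, which is impossible. An infinite irreducible subgroup
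contains a pseudo-Anosov class by Ivanov's theorem \cite{iv}.
\end{proof}

Choose a basis $m_1,\dots,m_n$ of $F$ consisting of meridians, such that $m_0:=(m_1\cdots m_n)^{-1}$ is
a meridian of $O$. Let $|w|$ be the word length.

\begin{lema}
\label{count}
Let $\phi\in\aut(F)$ represent a pseudo-Anosov class, and let $C>0$. There is $d\geq1$ such that, for
all large $r$, at most $2^r$ elements $w\in F$ satisfy $|w|,|\phi^d(w)|,|\phi^{-d}(w)|\leq Cr$.
\end{lema}

\begin{proof}
Let $\|w\|$ be the least number of powers $m_i^e$, $0\leq i\leq n$, whose product is $w$. Lift the
singular flat metric of the pseudo-Anosov map to the universal cover of $\Sigma$ and complete it. Fix
a point $o$ and put $\delta(w):=\dist(o,wo)$. This space is a piecewise Euclidean complex with
finitely many $F$-orbits of cells, and its non-trivial stabilizers are the conjugates of the groups
$\langle m_i\rangle$. Hence $\|w\|\leq c\,\delta(w)+c$ and $\delta(w)\leq c|w|$ for some $c$.

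The automorphism $\phi$ is realized by an affine map with derivative
$\operatorname{diag}(\lambda,\lambda^{-1})$, $\lambda>1$, and this map takes geodesics to geodesics.
Therefore
$$
\delta(\phi^d(w))+\delta(\phi^{-d}(w))\geq\lambda^d\delta(w)-c_d,
$$
with $c_d$ independent of $w$. Given $\varepsilon>0$, we can thus choose $d$ so that, for large $r$,
the elements to be counted satisfy $\|w\|\leq k:=\lfloor\varepsilon r\rfloor$. The reduced word of
such an element is a concatenation of $k$ possibly empty subwords of powers $m_i^e$. There are at most
$4n$ such subwords of each length. So there are at most $(4n)^k\binom{\lfloor Cr\rfloor+k}{k}$
elements, which is less than $2^r$ if $\varepsilon$ is small.
\end{proof}

\section{Quasi-isometries and fibers}
\label{fibers}

Give $G$ the left-invariant word metric defined by $m_1,\dots,m_n$ and lifts of a basis of $Q$. Let
$T$ be the Cayley tree of $Q$. Each \emph{fiber} $F_t:=\pi^{-1}(t)$, $t\in Q$, spans a tree, and points
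of a fiber at bounded distance in $G$ are at bounded distance in this tree. Any two fibers are at
finite Hausdorff distance, which identifies all their boundaries with $\partial F$. Left multiplication
by $g\in G$ then acts on $\partial F$ through the image of $g$ in $E$. The action of $E$ on
$\partial F$ is faithful.

\begin{prop}
\label{fib}
Suppose that $G$ and $G'$ are quasi-isometric and that $\rho'$ is not injective. Then there are a
quasi-isometry $f:G'\to G$, a homeomorphism $h:\partial F'\to\partial F$ and a constant $A$ with the
following property: for every $g'\in G'$, the map $f(g')^{-1}\circ h\circ g'$ is induced by an
$(A,A)$-quasi-isometry $F'\to F$ sending $1$ to $1$.
\end{prop}

\begin{proof}
The proof takes four steps. Fix a cyclically reduced $q\in Q$ with $\rho(q)$ pseudo-Anosov, and a lift
$\tilde q\in G$. Let $\phi\in\aut(F)$ be conjugation by $\tilde q$.

\begin{paso}
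\label{s1}
Let $f:G'\to G$ be a quasi-isometry. There is no sequence $a_0,a_1,\dots$ in $F'$ for which both
$|a_j^{-1}a_{j+1}|$ and $\dist(\pi f(a_j),q^j)$ are bounded.
\end{paso}

Suppose there is one. Choose an integer $D$ and a path $\sigma(0),\sigma(1),\dots$ in $F'$, with steps
of length at most $1$, such that $\sigma(Dj)=a_j$. The group $Z'\cong\ker\rho'$ is a non-trivial
normal subgroup of $Q'$, so it contains a free group $K$ of rank two. Fix a basis of $K$. We shall
choose integers $d\ll r\ll R$, in this order. The constants $C,C_1,C_2$, and the bounds implied by the
word ``near'', depend neither on them nor on the element $k$ below.

Let $k\in K$ have length $r$, with prefixes $k_0=1,\dots,k_r=k$. On the integer points of the
rectangle $[0,DR]\times[0,r]$ define
$$
u(s,i):=f(\sigma(s)k_i)=f(k_i\sigma(s)).
$$
The two expressions show that $u$ is $C$-Lipschitz. Let $\eta:T\to\br$ be the nearest-point projection
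to the axis of $q$, parametrized so that $\eta(q^j)=j+\theta$. Here $\theta>0$ is small, so that no
vertex has an integer value. Cut each unit square of the rectangle into two triangles and extend
$\eta\pi u$ linearly to a function $H$. Then $|H(s,i)-s/D|\leq C(i+1)$.

For each integer $j\in[R/4,3R/4]$, the level set $H=j$ is a $1$-manifold which separates the left side
of the rectangle from the right side. So it contains an arc from the bottom to the top. Let $\lambda_j$
be the leftmost such arc, $s_j$ the abscissa of its upper end, and $n_j$ the number of triangles it
meets. The $s_j$ increase with $j$, so $\sum_j(s_{j+d}-s_{j-d})\leq2dDR$. Each triangle meets boundedly
many integer levels, so $\sum_jn_j\leq CRr$. Hence, for a suitable $C_1$, at least half of the
integers $j\in[R/3,2R/3]$ satisfy
\begin{equation}
\label{good}
n_{j-d}+n_j+n_{j+d}\leq C_1r,\qquad s_{j+d}-s_{j-d}\leq C_1d.
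\end{equation}
By averaging, we may fix one $j$ such that \eqref{good} holds for at least half of the
$4\cdot3^{r-1}$ elements $k$.

Take such a $k$, and let $l\in\{j-d,j,j+d\}$. A triangle which meets $\lambda_l$ has vertices on both
sides of the level $l$. Since $T$ is a tree, $u$ maps its vertices near the fiber $F_{q^l}$. The lower
end of $\lambda_l$ is near $(Dl,0)$. Choose $y_l\in F_{q^l}$ near $f(a_l)$, independently of $k$.
Choose $x_l\in F_{q^l}$ near $u(\lfloor s_l\rfloor,r)$, and put $w_l:=y_l^{-1}x_l\in F$. Following
$\lambda_l$ gives $|w_l|\leq Cn_l$. Moreover,
$$
w_{j\pm d}=(y_j^{-1}y_{j\pm d})^{-1}\,w_j\,(x_j^{-1}x_{j\pm d}),
$$
and by \eqref{good} the two elements in parentheses, which lie in $\tilde q^{\pm d}F$, have length
bounded in terms of $d$. So $|\phi^{\mp d}(w_j)|-|w_{j\pm d}|$ is bounded in terms of $d$. It follows
that
$$
|w_j|,\ |\phi^d(w_j)|,\ |\phi^{-d}(w_j)|\leq C_2r
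$$
when $r$ is large compared with $d$. Choose $d$ by Lemma~\ref{count} for the constant $C_2$. Then $w_j$
takes at most $2^r$ values.

On the other hand, $w_j$ determines $x_j=y_jw_j$, which is near $f(kF')$. So it determines $\pi'(k)$,
and hence $k$, up to boundedly many choices. This is a contradiction for large $r$.

\begin{paso}
There is a quasi-isometry $f:G'\to G$ such that the limit set of $\pi f(F')$ is not all of
$\partial T$.
\end{paso}

Let $\Omega$ be the set of $A$-Lipschitz maps $f:G'\to G$ for which there is an $A$-Lipschitz map
$\bar f:G\to G'$ such that $f\bar f$ and $\bar ff$ move points by at most $A$. Choose $A$ so that
$\Omega\neq\emptyset$. This set is invariant under left translations of $G$ and of $G'$, and
$\Omega_1:=\{f\in\Omega\mid f(1)=1\}$ is compact for pointwise convergence.

Suppose that $\pi f(F')$ is $A$-dense in $Q$ for every $f\in\Omega$. By compactness there is $D$ such
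that, for all $f\in\Omega_1$ and all $v\in Q$ with $|v|\leq A+|q|$, some $a\in F'$ satisfies
$|a|\leq D$ and $\dist(\pi f(a),v)\leq A$. Fix $f\in\Omega_1$ and put $a_0:=1$. Given $a_j$ with
$\dist(\pi f(a_j),q^j)\leq A$, apply this to the map $x\mapsto f(a_j)^{-1}f(a_jx)$ and to
$v=\pi f(a_j)^{-1}q^{j+1}$, and put $a_{j+1}:=a_ja$. The resulting sequence contradicts
Step~\ref{s1}.

So for some $f\in\Omega$ the set $\pi f(F')$ misses the $A$-ball about a vertex $v$. Any two of its
points are joined within it by a chain with steps at most $A$. It therefore lies in one component of
$T\setminus\{v\}$. We fix this $f$ and a corresponding $\bar f$.

\medskip
The remaining steps use homology. Let $X$ be the Cayley $2$-complex of the usual presentation of
$G=F\rtimes Q$. It is contractible and maps onto $T$, the part over an edge being the mapping cylinder
of a map between two fiber trees. By \emph{cycles} we mean locally finite cellular cycles modulo $2$.
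A $1$-cycle in a fiber tree amounts to a finitely additive $\bz/2$-valued measure of total mass zero on
the clopen subsets of $\partial F$. A $2$-cycle $z$ in $X$ amounts to a family of such measures $z_e$,
indexed by the edges of $T$, with $\sum_{e\ni v}z_e=0$ at each vertex $v$. In particular, if $z\neq0$
then $\pi(\supp z)$ contains a line.

Let $c$ be a $1$-cycle in $T$, for instance a line, and let $\alpha$ be a pair of distinct points of
$\partial F$. We write $c\times\alpha$ for the $2$-cycle such that $z_e$ is the geodesic with ends
$\alpha$ for $e\subset c$, and $z_e=0$ otherwise.

The maps $f$ and $\bar f$ extend to cellular maps which are inverse to each other up to bounded
homotopy. As there are no $3$-cells, they induce inverse isomorphisms $f_*$, $\bar f_*$ on $2$-cycles.
Consequently $\supp f_*z$ is at uniformly bounded Hausdorff distance from $f(\supp z)$.

\begin{paso}
\label{s3}
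The sets $\pi f(F')$ and $\pi'\bar f(F)$ are bounded.
\end{paso}

Let $\Lambda\subset\partial T$ and $\Lambda'\subset\partial T'$ be their limit sets. These do not
change if $F'$ or $F$ is replaced by another fiber. Suppose that $\Lambda'$ has two points, and let
$t'$ be a vertex on the line joining them. For every $t\in Q$, the set $\pi'\bar f(F_t)$ must pass
within $A$ of $t'$. Then $\pi f(F'_{t'})$ is coarsely dense in $T$, contrary to
$\Lambda\neq\partial T$. So $\#\Lambda'\leq1$. In particular $\Lambda'\neq\partial T'$, and the same
argument gives $\#\Lambda\leq1$.

Suppose that $\Lambda'=\{\xi\}$. Choose a line $\ell'\subset T'$ which does not end at $\xi$, and let
$t'$ be the projection of $\xi$ to $\ell'$. Let $x\in G'$ lie over $\ell'$, and put $t:=\pi f(x)$. The
set $\pi'\bar f(F_t)$ passes within $A$ of $\pi'(x)$ and accumulates at $\xi$, so it passes within $A$
of $t'$. Hence $t$ is uniformly close to $\pi f(F'_{t'})$. It follows that the support of the non-zero
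cycle $f_*(\ell'\times\alpha)$ projects into a bounded neighborhood of $\pi f(F'_{t'})$. This
neighborhood contains no line, because $\#\Lambda\leq1$. So $\Lambda'=\emptyset$, and likewise
$\Lambda=\emptyset$.

\medskip
By Step~\ref{s3}, $f$ and $\bar f$ induce quasi-inverse quasi-isometries between $F'$ and $F$. Let
$h:\partial F'\to\partial F$ be the boundary map.

\begin{paso}
The sets $\pi f(F'_{t'})$ and $\pi'\bar f(F_t)$ have uniformly bounded diameters.
\end{paso}

Let $z=\ell'\times\alpha$, with $\ell'$ a line, and let $e$ be an edge of $T$. By Step~\ref{s3}, only
the part of $\supp z$ over a bounded subset of $T'$ is mapped near the fiber over $e$. So $(f_*z)_e$ is
a cycle in a tree, lying within finite distance of the geodesic $h\alpha$. It is therefore zero or
equal to that geodesic. Thus $f_*z=c\times h\alpha$ for a non-zero cycle $c$ in $T$.

Take a line $\ell\subset c$. In the same way $\bar f_*(\ell\times h\alpha)=c'\times\alpha$ with
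$c'\neq0$. Comparing supports, $c'$ lies within bounded distance of $\ell'$, so $c'=\ell'$. Hence
$f_*(\ell'\times\alpha)=\ell\times h\alpha$.

Apply this to the three lines of a tripod with center $t'$. Their sum is zero, so the three
corresponding lines of $T$ also have sum zero and form a tripod. The map $\pi f$ sends the geodesic
$\alpha$ of $F'_{t'}$ uniformly close to each of these three lines, and hence uniformly close to the
center of their tripod. Any two points of $F'_{t'}$ lie on such a geodesic. This proves the claim for
$f$, and the case of $\bar f$ is symmetric.

\medskip
For $g'\in G'$, the map $a\mapsto f(g')^{-1}f(g'a)$ now takes $F'$ uniformly close to $F$. Projecting
to $F$ gives a uniformly Lipschitz map sending $1$ to $1$, and $\bar f$ provides a uniform
quasi-inverse. Its boundary map is $f(g')^{-1}hg'$. After enlarging $A$, the proposition follows.
\end{proof}

\section{Coarse classification}

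Give the compact core of $\Sigma$ a hyperbolic metric with geodesic boundary, so that $\partial F$
becomes a cyclically ordered subset of the circle. A \emph{geodesic} will be a hyperbolic line with
both ends in $\partial F$. It is \emph{peripheral} if it covers a boundary component. If geodesics
$\alpha,\delta$ have no common end, let $o(\alpha,\delta)=o(\delta,\alpha)$ be the length of the
orthogonal projection of one onto the other. This function is $F$-invariant.

\begin{dfn}
For a subgroup $H\subset E$, let $\scn(H)$ be the set of geodesics $\alpha$ such that
$\sup_{g\in H}o(g\alpha,g\delta)<\infty$ for every $\delta$ having no end in common with $\alpha$.
\end{dfn}

Conjugating a multitwist by a high power of a pseudo-Anosov class, we find two multitwists in $\Gamma$
whose multicurves $c_1,c_2$ have no common component and together fill $\Sigma$.

\begin{lema}
\label{pattern}
\leavevmode
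\begin{enumerate}[{\rm(a)}]
\item If $\tau\in E$ represents a multitwist about a multicurve $c$, then the closure of
$\scn(\langle\tau\rangle)$ is the set of geodesics which cross no lift of $c$.
\item $\scn(E)$ is the set of peripheral geodesics.
\end{enumerate}
\end{lema}

\begin{proof}
(a) The numbers $o(\tau^m\alpha,\tau^m\delta)$ do not depend on the representative $\tau$. The lifts
of $c$ cut the universal cover into pieces. Given a piece $P$, choose $\tau$ to fix its limit set
pointwise. Then $\tau$ preserves the closed interval of $\partial F$ cut off by each lift bounding
$P$.

Let $\alpha$ be an axis of an element of $F$ which lies in the interior of $P$. The $\tau$-orbit of a
point of $\partial F\setminus\partial\alpha$ stays in a compact subset of
$\partial F\setminus\partial\alpha$. Hence $\alpha\in\scn(\langle\tau\rangle)$. Such axes are dense
among the geodesics contained in $P$.

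Now let $\alpha$ cross a lift $\delta$ of $c$, separating $P$ from a piece $P_1$. On the limit set of
$P_1$, the map $\tau$ acts as a non-trivial translation $t\in F$ along $\delta$. One end of
$\tau^m\alpha$ stays in a compact subset of $\partial F\setminus\partial\delta$. The other lies in the
image under $t^m$ of such a compact set. So $o(\tau^m\alpha,\tau^m\delta)\to\infty$.

(b) A non-peripheral geodesic crosses a lift of $c_1$ or $c_2$, so it is not in $\scn(E)$ by (a). Let
$\alpha$ be peripheral, with stabilizer $\langle t\rangle$. The set
$\partial F\setminus\partial\alpha$ is linearly ordered and projects monotonically to $\alpha$. The
ends of a given $\delta$ lie between $\zeta$ and $t^m\zeta$ for some $\zeta$ and some $m>0$. Every
$g\in E$ preserves the cyclic order, so $o(g\alpha,g\delta)$ is at most $m$ times the length of a
boundary component.
\end{proof}

\begin{thm}
\label{class}
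Let $\sca$ and $\sca'$ be fibered arrangements, and suppose that $\rho'$ is not injective. The
following are equivalent:
\begin{enumerate}[{\rm(i)}]
\item $G$ and $G'$ are quasi-isometric;
\item $G$ and $G'$ have isomorphic subgroups of finite index;
\item $\rho$ is not injective, and there is an isomorphism $E_0'\to E_0$ between subgroups of finite
index in $E'$ and $E$ which takes $E_0'\cap F'$ onto $E_0\cap F$.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (ii) implies (i).

\smallskip
(i)$\Rightarrow$(iii). Take $f,h,A$ from Proposition~\ref{fib}. Let $\sck$ be the set of boundary maps
of $(A,A)$-quasi-isometries $F'\to F$ sending $1$ to $1$. Since $f$ is coarsely onto, after enlarging
$A$ we have:
\begin{equation}
\label{rel}
\text{every $g\in E$, and every $g'\in E'$, occurs in a pair $(g,g')$ with }ghg'^{-1}\in\sck.
\end{equation}
By the Morse lemma, the elements of $\sck$ change $o$ by at most uniform multiplicative and additive
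constants. So $o(gh\alpha,gh\delta)$ and $o(g'\alpha,g'\delta)$ are uniformly comparable for the pairs
in \eqref{rel}. By Lemma~\ref{pattern}(b), $h$ matches the peripheral geodesics. It thus descends to a
homeomorphism of the circles obtained by identifying the two ends of each of them. Hence $h$ preserves
or reverses the cyclic order.

Identify $\partial F'$ with $\partial F$ by $h$, so that $E$ and $E'$ act on the same set. Let $\scd$
be the group of homeomorphisms of $\partial F$ which preserve the cyclic order and, for each multitwist
in $\Gamma$, the set of lifts of its multicurve. Clearly $F\subset\scd$.

\emph{We have $F'\subset\scd$.} Let $\tau\in E$ represent a multitwist about $c$, and let $g'_m$ be
paired with $\tau^m$ in \eqref{rel}. Membership in $\scn(\langle\tau\rangle)$ can be tested with the
functions $o(g'_m\alpha,g'_m\delta)$, computed on $\Sigma'$. These are $F'$-invariant, since $F'$ is
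normal in $E'$. So $F'$ preserves the closure of $\scn(\langle\tau\rangle)$. By
Lemma~\ref{pattern}(a), the lifts of $c$ are exactly the non-peripheral members of this closure which
cross no other member.

\emph{The index $[\scd:F]$ is finite.} Consider the pairs $(\alpha,\delta)$ formed by an oriented lift
of $c_1$ and a lift of $c_2$ crossing it. They form finitely many $F$-orbits, so it suffices to show
that $\scd$ acts freely on them. The lifts of $c_2$ which cross $\alpha$ are ordered like $\bz$, so an
element fixing $(\alpha,\delta)$ fixes all of them, with their orientations. We can repeat the
argument along each of these. The union of all lifts is connected, because $c_1\cup c_2$ fills. Hence
the element fixes the ends of all lifts, which are dense in $\partial F$.

By these two facts and their symmetric counterparts, $F_0:=F\cap F'$ has finite index in both $F$ and
$F'$.

\emph{The set $\sck_0:=\sck\cap EE'$ is finite.} An element $\kappa=gg'^{-1}$ of $\sck_0$ conjugates
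$g'F_0g'^{-1}$ into $F$. This subgroup of $F'$ has fixed index, so there are finitely many
possibilities for it. For each of its generators $a$, the length of $\kappa a\kappa^{-1}\in F$ is
bounded in terms of $|a|$ and $A$. So only finitely many homomorphisms occur. Each of them determines
$\kappa$, since attracting fixed points are dense.

By \eqref{rel}, $E'\subset\sck_0^{-1}E$ and $E\subset\sck_0E'$. So $E_0:=E\cap E'$ has finite index in
both groups. Since $E/F$ and $E'/F'$ are torsion-free, $E_0\cap F=E_0\cap F'=F_0$. Finally, for
$k\in Z'$ the element $f(k)^{-1}$ acts as a member of $\sck_0$. The infinite set $f(Z')$ thus has
finite image in $E$, and so $Z\neq1$.

\smallskip
(iii)$\Rightarrow$(ii). Identify $E_0'$ with $E_0$ and put $\Delta:=E_0/(E_0\cap F)$. The preimages of
$E_0$ in $G$ and $G'$ are fiber products $E_0\times_\Delta Q_0$ and $E_0\times_\Delta Q_0'$. Here
$Q_0,Q_0'$ are finitely generated non-abelian free groups which map onto $\Delta$ with non-trivial
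kernels. It suffices to show that they have subgroups of finite index which are isomorphic over
$\Delta$.

By M.~Hall's theorem \cite{hall}, a non-trivial element of a free group belongs to a basis of a
subgroup of finite index. Apply this to an element of each kernel, and then restrict to the preimages
of the intersection of the two images in $\Delta$. We may thus assume that $Q_0=P*\langle k\rangle$ and
$Q_0'=P'*\langle k'\rangle$ have the same image, and that $k,k'$ map to $1$. Let $p,p'\geq1$ be the
ranks of $P,P'$.

The kernel of the map $Q_0\to\bz/2p'$ given by $P\mapsto0$, $k\mapsto1$, is the free product of
$\langle k^{2p'}\rangle$ and $2p'$ conjugates of $P$. By Nielsen moves, it has a basis made of a basis
of $P$ and $2pp'+1-p\geq p'$ elements with trivial image. Multiplying $p'$ of the latter by elements
of $P$, we can give them the same images as a basis of $P'$. The symmetric construction in $Q_0'$
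gives a free group of the same rank $2pp'+1$, with a basis having the same list of images.
\end{proof}

The finite covers of the fibers which are implicit in (iii) can often be avoided.

\begin{dfn}
A fibered arrangement is \emph{primitive} if it has at least four horizontal lines, an idle line, and
two simple lines whose crossings lie on a common horizontal line.
\end{dfn}

\begin{cor}
\label{desc}
If $\sca$ and $\sca'$ are primitive and have quasi-isometric groups, there is a homeomorphism
$\beta:\Sigma'\to\Sigma$ such that $\beta\Gamma'\beta^{-1}\cap\Gamma$ has finite index in both
$\beta\Gamma'\beta^{-1}$ and $\Gamma$.
\end{cor}

\begin{proof}
Keep the notation of the proof of (i)$\Rightarrow$(iii). We claim that $\scd=F$. Take a normal
subgroup $F_1\subset F$ of finite index in $\scd$. Then $\scd/F_1$ is a finite group of mapping
classes of the corresponding cover of $\Sigma$. By Nielsen realization \cite{ke}, it acts by
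isometries for some complete hyperbolic metric of finite area. We obtain an orbifold covering
$\Sigma=\mathbb H^2/F\to\mathbb H^2/\scd$ of degree $m=[\scd:F]$, which extends to a branched covering
of spheres.

A simple line with crossing $L\cap L'$ gives a Dehn twist in $\Gamma$ about a closed geodesic $c$
enclosing exactly the punctures $L,L'$. Since $\scd$ permutes the lifts of $c$, this curve is the full
preimage of its image, and the image is a simple closed curve or an arc. If it were an arc, both sides
of $c$ would cover its complement with the same degree. Their Euler characteristics $-1$ and $2-n$
would be equal, contrary to $n\geq4$. So each side of $c$ is a full preimage, and $\{L,L'\}$ is a
union of fibers of the branched covering.

The same holds for a second pair $\{L,L''\}$. Hence $L$, $L'$ and $L''$ are all totally ramified. The
Riemann--Hurwitz formula gives $3(m-1)\leq2m-2$, so $m=1$.

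Thus $F'\subset F$, and $F'=F$ by symmetry. This identification respects peripheral subgroups, so it
is induced by a homeomorphism $\beta$, by the Dehn--Nielsen--Baer theorem. The assertion follows
because $E\cap E'$ has finite index in $E$ and in $E'$.
\end{proof}

\section{A counterexample}
\label{example}

Let $\gamma^2+\gamma-1=0$. In affine coordinates, with $O$ the point at infinity of the $y$-axis,
consider the six horizontal lines
\begin{gather*}
L_1:y=x,\qquad L_2:y=\gamma(x-1),\qquad L_3:y=\gamma x+1,\\
L_4:y=1,\qquad L_5:y=0,\qquad N:y=-\gamma^2x-\gamma,
\end{gather*}
and the eight vertical lines of the following table. A crossing is denoted by the horizontal lines
through it, with $i$ standing for $L_i$.
$$
\begin{array}{c|c|l}
\text{line}&x&\text{crossings}\\ \hline
M_1&\infty&23,\ 45\\
M_2&0&15,\ 34,\ 2N\\
M_3&1&14,\ 25\\
M_4&-\gamma-1&12,\ 35N
\end{array}
\qquad\qquad
\begin{array}{c|c|l}
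\text{line}&x&\text{crossings}\\ \hline
M_5&\gamma+2&13,\ 24\\
M_6&-(2\gamma+1)/5&1N\\
M_7&-2\gamma-3&4N\\
M_8&-1&\text{none}
\end{array}
$$
Let $\scs^\pm$ be the real arrangements obtained for $\gamma=\frac{-1\pm\sqrt5}2$. All fifteen pairs
of horizontal lines appear in the table, so $\scs^\pm$ are fibered. The lines $M_6,M_7,M_8$ show that
they are primitive. Deleting these three lines gives the arrangements $\sch^\pm$ of \cite{accm}, and
deleting $N$ as well gives the fibered arrangements $\scc^\pm$ of that paper.

\begin{lema}
\label{pure}
A homeomorphism $\beta$ between the fibers of $\scs^-$ and $\scs^+$ as in Corollary~\ref{desc}
preserves the labels of all punctures.
\end{lema}

\begin{proof}
Let $s$ be the induced permutation of $\{1,\dots,5,N,O\}$. By Lemma~\ref{four} it preserves
$\{3,5,N,O\}$, which is the only set of four punctures with trivial monodromy.

The space $H_1(\pmcg(\Sigma);\bq)$ is generated by the classes $e_{ij}$ of twists about two punctures,
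with the relations $\sum_{j\neq i}e_{ij}=0$ for each $i$. A twist about a set $I$ of punctures has
class $\sum_{\{i,j\}\subset I}e_{ij}$. The map $\beta$ acts by permuting the indices, up to a global
sign. Both monodromy groups span the same subspace $W$, so $s$ preserves $W$. Eliminate the $e_{iO}$
by means of the relations. Then a vector lies in $W$ if and only if, for each row of the table, all
the pairs meeting on that vertical line have the same coefficient.

The only $e_{ij}$ in $W$, including those with $j=O$, are $e_{1N}$ and $e_{4N}$. So $s$ fixes $N$,
preserves $\{1,4\}$ and $\{3,5,O\}$, and fixes $2$. The vector $e_{14}+e_{25}\in W$ is sent to
$e_{14}+e_{2,s(5)}$. Comparing the coefficients of $e_{14}$ and $e_{25}$ gives $s(5)=5$. The same
comparison for the image $e_{2,s(3)}+e_{s(4),5}$ of $e_{23}+e_{45}$ excludes $s(3)=O$. So $s(3)=3$,
and then $s(4)=4$.
\end{proof}

The next lemma replaces the computer calculation of \cite{accm} by a comparison which is insensitive
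to finite index. It uses Thurston's construction \cite{th} for the diagram $A_4$, which gives the
Veech surface of the regular pentagon \cite{ve}. The operator $\Theta$ below is the real multiplication
on its homology; compare \cite{mc}.

\begin{lema}
\label{pent}
No label-preserving homeomorphism $\beta$ between the fibers of $\scc^-$ and $\scc^+$ makes their
monodromy groups commensurable.
\end{lema}

\begin{proof}
Take the fibers over a large real $x$ and number the finite punctures $1,\dots,5$ from top to bottom.
They are $(L_1,L_3,L_2,L_4,L_5)$ for $\scc^+$ and $(L_1,L_4,L_5,L_2,L_3)$ for $\scc^-$. As $x$
decreases, the crossings of both arrangements occur alternately in the positions $12,34$ and $23,45$.
Let $\sigma_i$ be the standard half-twists, and put $a:=\sigma_1\sigma_3$, $b:=\sigma_2\sigma_4$. As
computed in \cite[\S4]{accm}, both monodromy groups become
$$
\Gamma_0=\langle a^2,\ ab^2a^{-1},\ (ab)a^2(ab)^{-1},\ (aba)b^2(aba)^{-1}\rangle.
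$$
So $\beta$ would be a homeomorphism of one six-punctured sphere which commensurates $\Gamma_0$, fixes
$O$, and permutes the positions by the cycle $(2\,4\,5\,3)$.

Let $Y$ be the double cover branched at the six punctures. Homeomorphisms of the punctured sphere act
on $V:=H_1(Y;\br)$, up to sign. The segments $[i,i+1]$ lift to a basis $v_1,\dots,v_4$ of
$H_1(Y;\bz)$. Put $Jv_i:=v_{i-1}+v_{i+1}$, where $v_0=v_5=0$. The half-twist $\sigma_i$ acts as the
transvection along $v_i$. With suitable orientations,
$$
av_i=v_i,\quad bv_i=v_i-Jv_i\quad(i\text{ odd}),\qquad\qquad
av_i=v_i+Jv_i,\quad bv_i=v_i\quad(i\text{ even}).
$$
Hence $\Theta:=J^2$ commutes with $a$ and $b$. Its eigenvalues are $\mu_\pm^2$, where
$\mu_\pm:=\frac{\sqrt5\pm1}2$. On the eigenplane $V_\pm$, the maps $a$ and $b$ have matrices
$$
\begin{pmatrix}1&\mu_\pm\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\-\mu_\pm&1\end{pmatrix}.
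$$
Since $\mu_+=2\cos\frac\pi5$, the action on $V_+$ lies in a Hecke group and is discrete. On $V_-$, the
element $a^2b^2$ has trace $2\sqrt5-4\in(-2,2)$. The conjugate of this trace lies outside $[-2,2]$, so
$a^2b^2$ is a rotation of infinite order.

Now $a^{-1}\Gamma_0a$ contains $a^2$ and $b^2$. So every subgroup of finite index in $\Gamma_0$ acts
irreducibly on both planes, discretely on $V_+$ and non-discretely on $V_-$. These are then its only
invariant planes, and $\beta$ must preserve each of them. Thus $\beta$ commutes with $\Theta$.

Reduce modulo $2$. The group $H_1(Y;\bz/2)$ consists of the even sets of punctures modulo complements,
with $v_i=\{i,i+1\}$. We have
$$
\Theta\{1,2\}=v_1+v_3=\{5,O\},\qquad\Theta\{1,4\}=\Theta(v_1+v_2+v_3)=v_3+v_4=\{3,5\}.
$$
But $\beta$ sends $\{1,2\}$ to $\{1,4\}$, and $\{5,O\}$ to $\{2,O\}\neq\{3,5\}$. This is a
contradiction.
\end{proof}

\begin{thm}
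\label{main}
The real arrangements $\scs^+$ and $\scs^-$ are conjugate over $\bq(\sqrt5)$, and the groups
$G(\scs^+)$ and $G(\scs^-)$ are not quasi-isometric. In particular, these groups have no isomorphic
subgroups of finite index.
\end{thm}

\begin{proof}
A quasi-isometry would give a homeomorphism $\beta$ as in Corollary~\ref{desc}, which preserves labels
by Lemma~\ref{pure}. Filling in the puncture $N$ maps the monodromy groups of $\scs^\pm$ onto those of
$\scc^\pm$. This contradicts Lemma~\ref{pent}.
\end{proof}

\begin{obs}
The two complements are aspherical. Their groups are residually finite, being semidirect products of
finitely generated free groups. They have isomorphic profinite completions, because the complements
are conjugate varieties.
\end{obs}

\section{From topology to coarse geometry}
\label{general}

\begin{cnt}
\label{constr}
Let $\sca$ be an arrangement whose lines are defined over a field $\Bbbk\subset\bc$. Adding lines if
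necessary, we assume that they are not concurrent. All the following choices are made over $\Bbbk$.
\begin{enumerate}[(1)]
\item Choose $O\notin\bigcup\sca$. Let $\scv$ be the set of lines joining $O$ to the multiple points
of $\sca$; note that $\#\scv\geq3$.
\item Add a general line $\Delta$. Add also the set $\scp$ of lines joining a general point $p$ to the
points $\Delta\cap V$, $V\in\scv$.
\item On each line of $\sca\cup\scp\cup\{\Delta\}$ mark two general points. Add general lines through
the marked points, so that the numbers of horizontal lines through them are pairwise distinct and
larger than at any other point.
\item Add one more general line, then the vertical lines through all crossings, and finally an idle
line.
\end{enumerate}
The result $\scb\supset\sca$ is fibered. It is primitive, because all crossings of the general line in
(4) lie on simple lines.
\end{cnt}

\begin{thm}
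\label{upgrade}
Let $\scb_1,\scb_2$ be ordered complex realizations of the combinatorics of $\scb$, and let
$\sca_i\subset\scb_i$ correspond to $\sca$. If $G(\scb_1)$ and $G(\scb_2)$ are quasi-isometric, then
there is an order-preserving homeomorphism $(\bp^2,\bigcup\sca_1)\to(\bp^2,\bigcup\sca_2)$.
\end{thm}

\begin{proof}
\setcounter{paso}{0}
Both $\scb_i$ are primitive. Let $\beta:\Sigma_1\to\Sigma_2$ be given by Corollary~\ref{desc}.

\begin{paso}
The map $\beta$ preserves the labels of $O$ and of the lines in $\sca\cup\scp\cup\{\Delta\}$.
\end{paso}

Consider the maximal sets of at least four punctures in which every subset of four has trivial
monodromy. The map $\beta$ matches these sets. By Lemma~\ref{four}, they are the sets formed by $O$
and all the horizontal lines through a crossing of multiplicity at least three. The sets attached to
marked points are recognized by their cardinalities. The intersection of all of them is $\{O\}$, and
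the two sets attached to a line $L$ meet in $\{O,L\}$.

\begin{paso}
The monodromies of $\sca_1$ and $\sca_2$ are equivalent.
\end{paso}

Let $U_i$ be the pencil of vertical lines with $\scv_i$ removed. Let $\rho_i$ be the monodromy of the
punctures $\sca_i\cup\{O\}$, which is defined on $\pi_1(U_i)$. Keeping only these punctures, $\beta$
induces a homeomorphism $\beta_\sca$.

Now keep only the punctures $\scp_i\cup\{\Delta_i\}$. Projection from $p_i$ identifies each fiber,
punctured at $\scp_i$, with $\Delta_i\setminus\bigcup\scv_i\cong U_i$. In the fiber over $x\in U_i$,
the puncture $\Delta_i$ becomes the point $x$ itself. So this part of the monodromy is the
point-pushing homomorphism on $\pi_1(U_i)$, which is injective by Birman's exact sequence. Here
$\beta$ induces a homeomorphism $\psi:U_1\to U_2$ respecting base points and labels. It conjugates the
push along a loop $\omega$ to the push along $\psi_*\omega$.

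For $\omega$ in a subgroup of finite index in $\pi_1(U_1)$, the map $\beta$ conjugates the monodromy
of $\scb_1$ along some lift of $\omega$ to an element of the monodromy group of $\scb_2$. Comparing
the two parts of this element gives
$$
\beta_\sca\,\rho_1(\omega)\,\beta_\sca^{-1}=\rho_2(\psi_*\omega).
$$
By uniqueness of roots (Remark~\ref{basic}), this holds for every $\omega$.

\begin{paso}
This equivalence is induced by a homeomorphism of pairs.
\end{paso}

That braid monodromy determines the embedding is a theorem of Carmona \cite{car}; we give the short
argument needed here. Blow up $O$, and remove the fibers over a small open disk around each point of
$\scv_i$. By the previous step, the two remaining bundles of marked spheres are isomorphic over $\psi$,
respecting labels.

Let $D$ be one of the closed disks. Over $D$, the blown-up plane is the union of a bidisk
$D\times D_j$ around each crossing and a product $D\times S$. Here $S$ is a sphere with holes and
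marked points, at least three in total. The bundle isomorphism over $\partial D$ conjugates the two
multitwists. After a fiberwise isotopy, it therefore respects the tori $\partial D\times\partial D_j$.
It extends over $D\times S$, because the components of the homeomorphism group of the marked surface
$S$ are contractible. It then extends over each bidisk by coning, since the lines form a cone there.
Blowing down gives the required homeomorphism.
\end{proof}

Conjugate arrangements have the same ordered combinatorics, and $\scb$ is defined over the same field
as $\sca$. This gives the following.

\begin{cor}
\label{galois}
Let $\iota_1,\iota_2:\Bbbk\to\bc$ be field embeddings. The following are equivalent:
\begin{enumerate}[{\rm(i)}]
\item for some arrangement $\sca$ over $\Bbbk$, there is no order-preserving homeomorphism between
$(\bp^2,\bigcup\sca^{\iota_1})$ and $(\bp^2,\bigcup\sca^{\iota_2})$;
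\item for some arrangement $\scb$ over $\Bbbk$, the groups $G(\scb^{\iota_1})$ and
$G(\scb^{\iota_2})$ are not quasi-isometric.
\end{enumerate}
\end{cor}

\begin{cor}
\label{cyclo}
For every $m\geq3$ there is a real supersolvable arrangement over $\Bbbk=\bq(\cos\frac{2\pi}m)$ whose
$\varphi(m)/2$ conjugates have pairwise non-quasi-isometric groups.
\end{cor}

\begin{proof}
By Theorem~\ref{upgrade}, it suffices to find an arrangement $\sca$ over $\Bbbk$ whose conjugates have
pairwise different ordered embeddings. Put $c:=2+2\cos\frac{2\pi}m$. On a line $\ell$ consider the
projectivity $g(z):=c/(c-z)$, and let $S$ be the orbit of $\infty$. Under the embedding
$\cos\frac{2\pi}m\mapsto\cos\frac{2\pi a}m$, they become a projectivity $g_a$ of order $m$ and a set
$S_a$ of $m$ real points. The two fixed points of $g_a$ are not real, and their multipliers are
$e^{\pm2\pi ia/m}$.

Write $g$ as a product of three perspectivities $\ell\to\ell_1\to\ell_2\to\ell$ defined over $\Bbbk$.
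Let $\sca$ consist of $\ell,\ell_1,\ell_2$ and the three pencils of $m$ lines joining the centers to
the successive images of $S$. The source and the target of each perspectivity, punctured at $m$ points,
are deformation retracts of the complement of its pencil. The perspectivity is the resulting homotopy
equivalence. So an order-preserving homeomorphism between the conjugates with indices $a$ and $b$
commutes with each perspectivity up to homotopy. It restricts to a homeomorphism
$\chi:\ell\setminus S_a\to\ell\setminus S_b$ with $\chi g_a\simeq g_b\chi$.

Lift $g_a$ to a rotation of the universal cover $\mathbb H^2$ through the angle $2\pi a/m$. The
boundary map of a lift of $\chi$ conjugates it to a lift of $g_b$. The latter has finite order, so it
is a rotation through $\pm2\pi b/m$. Rotation numbers of circle homeomorphisms are conjugacy
invariants up to sign. Hence $a\equiv\pm b\pmod m$, and the two embeddings coincide.
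\end{proof}

\begin{obs}
By the Kronecker--Weber theorem, every automorphism of $\overline\bq$ which acts non-trivially on some
real abelian number field therefore changes the quasi-isometry type of the group of a real
arrangement.
\end{obs}

\end{document}
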